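\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm,geometry,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathcal{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\title{Emergence of needle domains in uniaxial ferromagnets and type-I superconductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the ground states of two thick plates in a strong normal field: a uniaxial ferromagnet near saturation, described by the full micromagnetic energy, and a type-I superconductor near its critical field, described by the usual sharp interface energy. In both cases the transition field and the minimal energy were known up to multiplicative constants. We determine these constants. The field at which the uniform state stops being the ground state is given, asymptotically and in closed form, by the optimal energy per unit volume of one slender needle. Beyond this field we obtain the leading order of the minimal energy and the mean profile of the minimizers whenever the volume fraction of the minority phase is small, including the regime of fully developed branching. Both plates lead to the same one-dimensional convex problem.
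\end{abstract}

\tableofcontents

\section{Introduction and main results}

Domain branching in ferromagnets and the intermediate state of type-I superconductors are two classical instances of patterns that result from a competition between surface tension and magnetostatic energy. Their theory goes back to Landau \cite{landau} and Lifshitz \cite{lifshitz}; see \cite{hubert} for the physical background. In both systems a strong applied field destroys the pattern. The questions addressed here are at which field this happens, and what the ground state looks like below that field.

Let the plate be $\Omega=\TT_\ell\times(0,1)$, where $\TT_\ell$ is the flat two-dimensional torus of side $\ell\ge1$. We write $x=(x',z)$, and primes on vectors denote horizontal components. The applied field is $(1-\delta)e_3$ with $\delta>0$ small. For the ferromagnet, the energy of a magnetization $m\in H^1(\Omega;\mathbb S^2)$ is
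\begin{equation}\label{EE}
\E(m):=\int_\Omega\left(w^2|\nabla m|^2+Q|m'|^2\right)dx+\big\|\Pi\big[(m-(1-\delta)e_3)\mathbf 1_\Omega\big]\big\|^2 .
\end{equation}
Here $\|\cdot\|$ is the norm of $L^2(\TT_\ell\times\R)$ and $\Pi$ is the orthogonal projection onto gradients. Up to an additive constant, the last term is the sum of the stray field and Zeeman energies. The quality factor $Q>0$ is arbitrary but fixed. The small parameter is the Bloch wall energy $\sigma:=4w\sqrt Q$, and the minority phase is described by $\chi:=(1-m_3)/2$.

For the superconductor we use the energy studied in \cite{cko04,ccko},
\begin{equation}\label{E}
E(\chi,B):=\sigma\int_\Omega|\nabla\chi|+\int_\Omega\left(|B'|^2+(1-\chi)(B_3-1)^2\right)dx+\int_{(\TT_\ell\times\R)\setminus\Omega}|B-(1-\delta)e_3|^2dx .
\end{equation}
Here $\chi\in BV(\Omega;\{0,1\})$ is the characteristic function of the superconducting phase, and the induction $B$ satisfies $\dv B=0$ in $\TT_\ell\times\R$ and $\chi B=0$ in $\Omega$. Both energies have minimizers, by the direct method. The \emph{uniform state} is $m=e_3$ for \eqref{EE} and $(\chi,B)=(0,(1-\delta)e_3)$ for \eqref{E}. Its energy is $\delta^2\ell^2$ in both cases.

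The scaling laws for these problems are well understood. For the ferromagnet without applied field they were proved in \cite{cko99}, and the existence of an asymptotic prefactor in \cite{ov}. For the superconductor in weak fields, a limit energy of branched transport type was derived in \cite{cgos}. The opposite regime $\delta\ll1$ was treated by Choksi, Conti, Kohn and Otto \cite{ccko} for the superconductor (see also \cite{cko04,cinti}) and by Kn\"upfer and Muratov \cite{km} for the ferromagnet. In our notation, these works show that the minimal energy per unit area is of order $\min\{\delta^2,\delta\sigma^{2/3}|\ln\delta|^{1/3}\}$, and they place the transition at $\delta\sim\sigma^{2/3}|\ln\sigma|^{1/3}$. The constants in the upper and lower bounds do not match. The precise value of the transition field was predicted in \cite{km} by a formal analysis of slender needles in a reduced model. To our knowledge, neither this value nor the prefactor of the energy has been established for either system.

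To state the results for both plates at once, we set
\begin{equation}\label{sg}
(s,\gamma):=\Big(2,\frac Q{1+Q}\Big)\ \text{ for }\E,\qquad (s,\gamma):=(1,1)\ \text{ for }E .
\end{equation}
Let $\tau=2.349\ldots$ be the unique positive solution of
\begin{equation}\label{tau}
\frac{\tau^3}3-\tau+\arctan\tau=\pi .
\end{equation}
Our first result locates the transition.

\begin{theorem}\label{t:crit}
Let
\begin{equation}\label{dc}
\delta_c:=\frac{\tau^2}{3}\left(\frac\gamma s\,\sigma^2|\ln\sigma|\right)^{1/3}.
\end{equation}
For every $\beta\in(0,1)$ there are $\sigma_0,\delta_0>0$, depending only on $\beta$ and $Q$, such that the following holds for both energies, all $\sigma<\sigma_0$ and all $\ell\ge1$:
\begin{enumerate}[(i)]
\item If $0<\delta\le(1-\beta)\delta_c$, the uniform state is the unique minimizer.
\item If $(1+\beta)\delta_c\le\delta\le\delta_0$, the uniform state is not a minimizer.
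\end{enumerate}
\end{theorem}

Beyond the threshold, the ground state is governed by a one-dimensional problem. A \emph{needle} is a function $A\in\mathcal A:=\{A\in H^1_0(0,1):A\ge0\}$, which represents a cross-sectional area. Its energy is
\begin{equation}\label{I}
I(A):=\int_0^1\left(\sqrt A+|A'|^2\right)dz .
\end{equation}
For $0<\lambda<\infty$ we define
\begin{equation}\label{g}
g(\lambda):=\inf\Big\{\sum_i\nu_iI(A_i)+\lambda\int_0^1\Big(1-\sum_i\nu_iA_i\Big)^2dz\Big\},
\end{equation}
where the infimum is over all finite families of needles $A_i\in\mathcal A$ and weights $\nu_i>0$. We put $g(\infty):=\sup_\lambda g(\lambda)$. We will see that $g(\infty)<\infty$, and that $\sum_i\nu_iA_i$ converges in $L^2(0,1)$ to a unique function $\rho_\lambda$ along minimizing sequences. We put $\rho_\infty:=1$. Finally, let
\begin{equation}\label{scal}
\delta_*:=\left(\frac\gamma s\,\sigma^2|\ln\delta|\right)^{1/3},\qquad \lambda:=\frac{\delta}{\delta_*},\qquad \rho(z):=\frac{s}{\delta\ell^2}\int_{\TT_\ell}\chi(x',z)\,dx' .
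\end{equation}

\begin{theorem}\label{t:main}
Let $\sigma\to0$ and $\delta\to0$ in such a way that $\lambda\to\lambda_0\in(0,\infty]$, and let $\ell\ge1$ vary arbitrarily. Then, for both energies:
\begin{enumerate}[(i)]
\item The minimal energy equals $\ell^2\delta\delta_*\,(g(\lambda_0)+o(1))$.
\item The profiles $\rho$ of minimizers converge to $\rho_{\lambda_0}$ in $L^2(0,1)$.
\end{enumerate}
Moreover, $g(\lambda)=\lambda$ and $\rho_\lambda=0$ for $\lambda\le\lambda_c:=\frac12(2/3)^{2/3}\tau^2$. For $\lambda_c<\lambda<\infty$ we have $g(\lambda)<\lambda$ and
\begin{equation}\label{curve}
c_*\Big(1-\frac{\lambda_c}\lambda\Big)\le\int_0^1\rho_\lambda\,dz\le1-\frac{\lambda_c}\lambda ,
\end{equation}
where $c_*\approx0.82$ is defined in Proposition \ref{p:dual}.
\end{theorem}

For the ferromagnet, part (ii) gives the magnetization curve: the mean of $m_3$ is $1-\delta(\int\rho_{\lambda_0}+o(1))$. The case $\lambda_0=\infty$ covers the whole range $\delta_c\ll\delta\ll1$, in which our construction refines through an unbounded number of generations towards the faces of the plate. Even there, straight and disjoint needles with circular cross-sections are optimal to leading order, so nothing is gained by joining them into trees. We do not have a closed formula for $g(\infty)$, and we identify the minimizers only through their horizontal averages.

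The strategy comes from the analysis of the Ohta--Kawasaki energy by Kn\"upfer, Muratov and Novaga \cite{kmn}; see also \cite{gms}. There, small bulk deviations of the order parameter are absorbed into a screened interaction, and this interaction is split into the self-energy of the droplets and a far field. The self-energy enters the limit only through its optimal value per unit volume, which fixes the threshold, and the far field contributes a quadratic term. In our problem, screening is due to the tilting of the magnetization, and the liquid drop energy is replaced by \eqref{I}. The latter is the familiar slender body approximation of the kind used in \cite{km}, and we claim no novelty for it.

Two features of the problem require new arguments. First, the self-energy of a needle is spread evenly over a diverging range of scales, so it cannot be isolated by one cutoff. We decompose the interaction into contributions of horizontal discs, in the manner of Fefferman and de la Llave \cite{fl}, and apply the optimal one-dimensional inequality to every column over such a disc, at every scale separately. Bounding a logarithmic energy scale by scale is reminiscent of the vortex estimates in \cite{jerrard,sandier}, but here no needles have to be identified. All errors are proportional to the volume or the energy of the minority phase, and this is why Theorem \ref{t:crit}(i) is an exact statement. Second, the far field depends on $z$. A single optimal ratio therefore has to be replaced by a family of weighted inequalities, which turns out to be the dual of \eqref{g}.

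In Sec.~\ref{sec:setting} we introduce the screened energy and solve the one-dimensional problems. Sec.~\ref{sec:sharp} contains the lower and upper bounds in the sharp interface setting. In Sec.~\ref{sec:diffuse} we extend them to the micromagnetic energy and prove the two theorems.

\section{Setting}\label{sec:setting}

Functions on $\Omega$ or on $(0,1)$ are extended by zero, and we omit the factor $\mathbf 1_\Omega$. A sequence of parameters is \emph{admissible} if $\sigma\to0$, $\delta\to0$, $\ell\ge1$ and $\liminf\lambda>0$. The symbol $o(1)$ refers to such a sequence and is uniform with respect to the configuration. We write $L:=|\ln\delta|$ and define the unit of cross-sectional area $a$ by
\begin{equation}\label{a}
2\sigma\sqrt{\pi a}=\frac{s^2\gamma L}{4\pi}\,a^2=s\delta_*a .
\end{equation}
The two equalities are consistent by \eqref{scal}. Along an admissible sequence,
\begin{equation}\label{adm}
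1\ll L\le C|\ln\sigma|,\qquad\lambda\le C\sigma^{-2/3},\qquad a\asymp(\sigma/L)^{2/3},\qquad\frac a\delta=\frac{4\pi}{s\gamma L\lambda}\to0 .
\end{equation}

\subsection{The screened interaction}

Let $\phi(z)$ be the horizontal average of $\chi$, so that $s\phi=\delta\rho$. We denote by $\hat\chi(k,\xi)$, with $k\in\frac{2\pi}\ell\mathbb Z^2$ and $\xi\in\R$, the Fourier transform normalized by $\|\chi\|^2=\sum_k\int|\hat\chi|^2d\xi$. The operator $\Pi$ acts as the projection onto the direction $(k,\xi)$. Separating the mode $k=0$, we get for every horizontal field $v\in L^2(\Omega)$
\begin{equation}\label{split}
\|\Pi[v+(\delta-s\chi)e_3]\|^2=\ell^2\delta^2\int_0^1(1-\rho)^2dz+\|\Pi[v-s(\chi-\phi)e_3]\|^2 .
\end{equation}
The first term on the right is the far field. To treat the second, define
\begin{equation}\label{N}
N(\chi):=s^2\gamma\sum_{k\ne0}\int_\R\frac{\xi^2}{|k|^2+\gamma\xi^2}\,|\hat\chi(k,\xi)|^2d\xi .
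\end{equation}
The minimum of $Q|\hat v|^2+|k\cdot\hat v-s\xi\hat\chi|^2/(|k|^2+\xi^2)$ over $\hat v$ is $s^2\xi^2|\hat\chi|^2/(\xi^2+(1+Q^{-1})|k|^2)$. For the ferromagnet this gives
\begin{equation}\label{screen}
Q\|v\|^2+\|\Pi[v-s(\chi-\phi)e_3]\|^2\ge N(\chi).
\end{equation}

For the superconductor, let $b:=B-(1-\delta)e_3-(\delta-\chi)e_3\mathbf 1_\Omega$. Since $\chi B=0$, the last two terms of \eqref{E} add up to $\|b\|^2$. Since $\dv B=0$, we have $\Pi b=-\Pi[(\delta-\chi)e_3]$. Hence
\begin{equation}\label{flat}
E(\chi,B)\ge E^\flat(\chi):=\sigma\int_\Omega|\nabla\chi|+\|\Pi[(\delta-\chi)e_3]\|^2=\sigma\int_\Omega|\nabla\chi|+N(\chi)+\ell^2\delta^2\int_0^1(1-\rho)^2dz .
\end{equation}

\subsection{The energy of a single needle}

The optimal energy per unit volume is
\begin{equation}\label{f*}
f^*:=\inf_{A\in\mathcal A\setminus\{0\}}\frac{I(A)}{\int_0^1A\,dz}.
\end{equation}
As in the liquid drop model \cite{franklieb,kmn}, an optimizer satisfies an equipartition identity. Here this identity determines it completely.

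\begin{proposition}\label{p:f*}
The infimum in \eqref{f*} is attained at a unique $A_*$, and $f^*=(2/3)^{2/3}\tau^2=2\lambda_c$.
\end{proposition}

\begin{proof}
Along a minimizing sequence, $\int|A'|^2\le C\int A$ gives a bound in $H^1$, and $\int\sqrt A\le C\int A$ gives $\max A\ge C^{-2}$. Hence a minimizer $A\neq0$ exists. Its restriction to a component of $\{A>0\}$ is again a minimizer. If that component had length $l<1$, stretching it to $(0,1)$ and multiplying by $l^{-4/3}$ would multiply the quotient by $l^{2/3}<1$. So $A>0$ in $(0,1)$, and $2A''=\frac1{2\sqrt A}-f^*$ there. Consequently
\[
|A'|^2=\sqrt A-f^*A+K
\]
for a constant $K$. Put $P:=\int\sqrt A$. Comparison with multiples of $A$ gives $\int|A'|^2=P/2$, and so $f^*\int A=3P/2$. Integrating the last display, we find $K=P>0$.

Set $y_0:=1/(2f^*)$ and define $t>0$ by $K=y_0t^2/2$. For $y=\sqrt A$ the equation becomes $4y^2|y'|^2=f^*(y_0^2(1+t^2)-(y-y_0)^2)$, and $A''<0$ where the right-hand side vanishes. The solution is therefore
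\begin{equation}\label{shape}
y=y_0\big(1+\sqrt{1+t^2}\cos\vartheta\big),\qquad dz=\frac{2y}{\sqrt{f^*}}\,d\vartheta,\qquad|\vartheta|\le\alpha:=\pi-\arctan t .
\end{equation}
The conditions $\int dz=1$ and $\int y\,dz=K$ read
\[
\frac{4y_0}{\sqrt{f^*}}(\alpha+t)=1,\qquad\frac{2y_0^2}{\sqrt{f^*}}\big(3(\alpha+t)+t^2\alpha\big)=\frac{y_0t^2}2 .
\]
Together they give $\alpha+t=t^3/3$, which is \eqref{tau}. The left-hand side of \eqref{tau} is strictly increasing, so $t=\tau$. Finally, $(f^*)^{3/2}=2(\alpha+\tau)=2\tau^3/3$.
\end{proof}

We also need weighted versions of the inequality $I(A)\ge f^*\int A$. Let
\[
\mathcal K:=\Big\{p\in L^2(0,1):\ p\text{ is bounded above, and }\int_0^1pA\,dz\le I(A)\text{ for all }A\in\mathcal A\Big\}.
\]
These inequalities are stable under the following relaxation. For $M\ge1$ and $0\le A\in L^2(0,1)$, put
\begin{align*}
D_M(A)&:=\min_{u\in H^1(\R)}\int_\R\left(|u'|^2+M(A-u)^2\right)dz=\int_\R\frac{M\xi^2}{M+\xi^2}|\hat A(\xi)|^2d\xi,\\
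I_M(A)&:=\int_0^1\min\{\sqrt A,MA\}\,dz+D_M(A).
\end{align*}

\begin{lemma}\label{l:relax}
For every $p\in\mathcal K$ and $\theta\in(0,1)$ there is $M\ge1$ such that $I_M(A)\ge\theta\int_0^1pA\,dz$ for all $0\le A\in L^2(0,1)$.
\end{lemma}

\begin{proof}
Otherwise there are $M\to\infty$ and $A_M$ with $I_M(A_M)<\theta\int pA_M\le CV_M$, where $V_M:=\int A_M>0$. Let $u_M$ be the minimizer in $D_M(A_M)$. Since $A_M=0$ outside $(0,1)$, we have
\[
\sup_{(0,1)}u_M^2+\|A_M\|_2^2\le CD_M(A_M)\le CV_M\le C\|A_M\|_2 .
\]
Thus $A_M$ is bounded in $L^2$, and $u_M$ is bounded in $H^1(\R)$.

Suppose that $V_M\to0$ along a subsequence, and fix $t>0$. For large $M$ we have $|u_M|\le t/2$ in $(0,1)$, so $A_M\le4(A_M-u_M)^2/t$ on $\{A_M>t\}$. On $\{A_M\le t\}$ we have $A_M\le(\sqrt t+M^{-1})\min\{\sqrt{A_M},MA_M\}$. It follows that
\[
V_M\le C\Big(\sqrt t+\frac1M+\frac4{tM}\Big)V_M ,
\]
which is impossible if $t$ is small and $M$ is large.

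Hence $V_M\ge c>0$. Since $A_M-u_M\to0$ in $L^2(\R)$, a subsequence of $A_M$ converges in $L^2$ and a.e.\ to some $A\in\mathcal A\setminus\{0\}$. By lower semicontinuity and Fatou's lemma, $I(A)\le\theta\int pA\le\theta I(A)$, a contradiction.
\end{proof}

\subsection{The limit energy}

For a family $(\nu_i,A_i)$ we call $\sum\nu_iA_i$ its \emph{density} and $\sum\nu_iI(A_i)$ its \emph{cost}.

\begin{proposition}\label{p:dual}
Let $0<\lambda<\infty$. The densities of every minimizing sequence in \eqref{g} converge in $L^2$ to the same function $\rho_\lambda\ge0$. The function $p_\lambda:=2\lambda(1-\rho_\lambda)$ belongs to $\mathcal K$, and for all $\rho\in L^2(0,1)$
\begin{equation}\label{dual}
\int_0^1\left(p_\lambda\rho+\lambda(1-\rho)^2\right)dz=g(\lambda)+\lambda\|\rho-\rho_\lambda\|_2^2 .
\end{equation}
The last assertions of Theorem \ref{t:main} hold, with $c_*:=(\int A_*)^2/\int A_*^2$.
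\end{proposition}

\begin{proof}
Two families can be merged after halving their weights. The parallelogram identity then shows that the densities converge to a unique limit $\rho_\lambda$, and so the costs converge to some $T$. Adding a needle $A$ with a small weight to a minimizing sequence gives $I(A)\ge\int p_\lambda A$. Multiplying all weights by a factor close to one gives $T=\int p_\lambda\rho_\lambda$. This implies \eqref{dual}. Taking $\rho=0$ there, we get $g(\lambda)=\lambda-\lambda\|\rho_\lambda\|_2^2$.

Since $T\ge2\lambda_c\int\rho_\lambda$, we have
\[
\lambda\Big(\int\rho_\lambda\Big)^2\le\lambda\|\rho_\lambda\|_2^2\le(\lambda-\lambda_c)\int\rho_\lambda .
\]
This gives $\rho_\lambda=0$ for $\lambda\le\lambda_c$, and the upper bound in \eqref{curve}. For $\lambda>\lambda_c$, the single needle $A_*$ with its optimal weight gives $g(\lambda)\le\lambda-c_*(\lambda-\lambda_c)^2/\lambda$. Hence $\|\rho_\lambda\|_2^2\ge c_*(1-\lambda_c/\lambda)^2$, and the lower bound in \eqref{curve} follows from the last display. The numerical value of $c_*$ is obtained from \eqref{shape}.
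\end{proof}

When $\lambda_0=\infty$ we need families whose density is exactly one away from the faces. Fix a smooth nondecreasing $\Phi:\R\to[0,\pi/2]$ with $\Phi=0$ on $(-\infty,1]$ and $\Phi=\pi/2$ on $[2,\infty)$. For $0<h<1/16$ put $h_j:=8^{-j}h$, $\bar z:=\min\{z,1-z\}$ and
\[
\omega_0:=\sin^2\Phi(\bar z/h),\qquad\omega_j:=\sin^2\Phi(\bar z/h_j)\cos^2\Phi(\bar z/h_{j-1})\quad(j\ge1).
\]
For $j\ge1$, the function $\omega_j$ is supported in $\{h_j\le\bar z\le16h_j\}$. Only consecutive supports meet, and $\sum_{j=0}^n\omega_j=\sin^2\Phi(\bar z/h_n)$. Moreover,
\begin{equation}\label{gen}
\nu I(\omega_j/\nu)\le Ch_j^{1/3}\qquad\text{if }j\ge1\text{ and }\tfrac1{16}h_j^{-4/3}\le\nu\le h_j^{-4/3},
\end{equation}
with $C$ universal. These costs are summable in $j$, so $g(\infty)<\infty$.

We call a family \emph{regular} if all its weights are equal and $\sqrt{A_i}\in C_c^\infty(0,1)$ for all $i$.

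\begin{lemma}\label{l:fam}
\begin{enumerate}[(i)]
\item The infimum in \eqref{g} may be restricted to regular families.
\item For every $\beta>0$ and every sufficiently small $h$ there is a regular family with density $\omega_0$ and cost at most $g(\infty)+\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functional $I$ is continuous in $H^1$. A needle can be approximated in $H^1$ by some $0\le A\in C_c^\infty$, and then by $\zeta^2(A+t)$, where $\zeta$ is a cutoff equal to one on the support of $A$ and $t>0$ is small. Replacing $(\nu_i,A_i)$ by $(\nu_i',\nu_iA_i/\nu_i')$, with $\nu_i'$ rational and close to $\nu_i$, preserves the density and changes the cost arbitrarily little. Repeating needles then makes all weights equal. This proves (i).

For (ii), take regular families that are almost optimal for $g(\mu)$, with $\mu\to\infty$. Their costs are at most $g(\infty)+\beta/2$, and their densities tend to $1$ in $L^2$. Compress them affinely to $(3h,1-3h)$, which multiplies the cost by at most $(1-6h)^{-1}$. Then average over translations against a standard mollifier $\psi_h$ supported in $(-h,h)$, and replace the average by a Riemann sum. This does not change the cost. For $\mu$ large we obtain a finite family supported in $\{\bar z\ge2h\}$, whose density $\tilde\rho$ differs from $\mathbf 1_{(3h,1-3h)}*\psi_h$ by at most $h^2$ in $H^1$ and in $L^\infty$.

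Multiply its weights by $1-h^2$. The missing density is
\[
\omega:=\omega_0-(1-h^2)\tilde\rho=\omega_0\big(1-(1-h^2)\tilde\rho\big),
\]
and the last factor is positive. Thus $\sqrt\omega\in C_c^\infty$. Since $\omega\le2h^2$ on $\{\bar z\ge4h\}$, we have $\int\sqrt\omega\le Ch$, and also $\int|\omega'|^2\le C/h$. Adding the needle $h^{4/3}\omega$ with weight $h^{-4/3}$ therefore costs at most $Ch^{1/3}$. It remains to equalize the weights as in (i).
\end{proof}

\section{Sharp interface energy}\label{sec:sharp}

\subsection{Lower bound}

The next proposition is the core of the paper. We allow $\chi$ to take values in $[0,1]$, in view of the application to the ferromagnet.

\begin{proposition}\label{p:lb}
Let $p\in\mathcal K$ and $\theta\in(0,1)$, and let $M$ be given by Lemma \ref{l:relax}. Along any admissible sequence, every $\chi:\Omega\to[0,1]$ with $\int_\Omega|\nabla'\chi|<\infty$ satisfies
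\begin{multline}\label{lb}
(1+o(1))\Big(\sigma\int_\Omega|\nabla'\chi|+N(\chi)\Big)+Ms\delta_*\int_\Omega\chi(1-\chi)\,dx\\
\ge\ell^2\delta\delta_*\Big(\theta\int_0^1p\rho\,dz-o(1)\int_0^1(\rho+\rho^2)\,dz\Big).
\end{multline}
\end{proposition}

\begin{proof}
Put $r_-:=\sqrt{aL}$ and $r_+:=\sqrt{a/\delta}$. By \eqref{adm} we have $r_+\to0$, and $\ln(r_+/r_-)=\frac12(L-\ln L)$. For $r\in(r_-,r_+)$ and $y\in\TT_\ell$, consider the column over the disc $B_r(y)$ and its rescaled cross-section
\[
A_{y,r}(z):=\frac1a\int_{B_r(y)}\chi(x',z)\,dx' .
\]
We write $\langle F\rangle_r:=(\pi r^2)^{-1}\int_{\TT_\ell}F(y)\,dy$. Then
\begin{equation}\label{vol}
sa\langle A_{y,r}(z)\rangle_r=\ell^2\delta\rho(z).
\end{equation}

\emph{Step 1: the perimeter.} Let $\tilde A_{y,r}\le A_{y,r}$ be defined with $\chi^2$ in place of $\chi$. The sharp Sobolev inequality in the plane, applied to $\chi(\cdot,z)\mathbf 1_{B_r(y)}$, gives for a.e.\ $y$ and $z$
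\[
2\sqrt{\pi a\tilde A_{y,r}(z)}\le\int_{B_r(y)}|\nabla'\chi(\cdot,z)|+\int_{\partial B_r(y)}\chi(\cdot,z).
\]
By concavity in $\tilde A\in[0,A]$, we have $\min\{\sqrt A,MA\}\le\sqrt{\tilde A}+M(A-\tilde A)$. Integrating in $y$ and $z$ and using \eqref{a}, we obtain
\begin{equation}\label{per}
s\delta_*a\Big\langle\int_0^1\min\{\sqrt{A_{y,r}},MA_{y,r}\}\,dz\Big\rangle_r\le\sigma\int_\Omega|\nabla'\chi|+Ms\delta_*\int_\Omega\chi(1-\chi)+\frac{2\sigma}r\int_\Omega\chi .
\end{equation}
Since $2\sigma/r_-=s\delta_*/\sqrt{\pi L}$, the last term is $o(1)\,\ell^2\delta\delta_*\int\rho$.

\emph{Step 2: the interaction.} With $J_1$ the Bessel function, Plancherel's theorem gives
\[
a^2\langle D_M(A_{y,r})\rangle_r=\sum_k\int_\R\frac{4\pi J_1(r|k|)^2}{|k|^2}\,\frac{M\xi^2}{M+\xi^2}\,|\hat\chi(k,\xi)|^2d\xi ,
\]
where the first fraction equals $\pi r^2$ for $k=0$. We integrate over $(r_-,r_+)$ with respect to $dr/r$. Since $\int_0^\infty J_1(t)^2\,dt/t=\frac12$ and $|J_1(t)|\le t/2$, the resulting multiplier is at most $\pi Mr_+^2/2$ for all $k$, and at most $2\pi\xi^2/|k|^2$ for $k\ne0$. For $k\ne0$ it is therefore at most
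\[
\Big(1+\frac{Mr_+^2}4\Big)\frac{2\pi\xi^2}{|k|^2+\gamma\xi^2}.
\]
It follows that
\begin{equation}\label{int}
\frac{s^2\gamma a^2}{2\pi}\int_{r_-}^{r_+}\langle D_M(A_{y,r})\rangle_r\frac{dr}r\le\Big(1+\frac{Mr_+^2}4\Big)N(\chi)+\frac{Mr_+^2}4\,\ell^2\delta^2\int_0^1\rho^2dz .
\end{equation}
Here $r_+^2\delta^2=a\delta=O(\delta\delta_*/L)$. By \eqref{a}, the left-hand side is $(1-L^{-1}\ln L)\,s\delta_*a$ times the mean of $\langle D_M(A_{y,r})\rangle_r$ with respect to the normalized measure $dr/r$.

\emph{Step 3: conclusion.} Take the same mean in \eqref{per}, and add \eqref{int} divided by $1-L^{-1}\ln L$. On the left we obtain the mean of $s\delta_*a\langle I_M(A_{y,r})\rangle_r$. By Lemma \ref{l:relax} and \eqref{vol}, this quantity is at least $\theta\ell^2\delta\delta_*\int p\rho$ for every $r$. This proves \eqref{lb}.
\end{proof}

\subsection{Upper bound}

\begin{proposition}\label{p:ub}
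Under the assumptions of Theorem \ref{t:main}, $\min E\le\ell^2\delta\delta_*(g(\lambda_0)+o(1))$.
\end{proposition}

\begin{proof}
We keep $s$ and $\gamma$ general in Steps 1--3, which will be used again for the ferromagnet. Fix $\beta>0$. Constants may depend on the regular family chosen below, but not on the parameters $\sigma,\delta,\ell$ or on the index $i$.

\emph{Step 1: the needles.} If $\lambda_0<\infty$, take a regular family that is within $\beta$ of $g(\lambda_0)$, and call its common weight $\nu$. If this family is empty, the uniform state serves as the competitor.

If $\lambda_0=\infty$, take the family of Lemma \ref{l:fam}(ii), with $h$ so small that the bounds \eqref{gen} add up to at most $\beta$. By repeating needles we may assume that $\nu\le h^{-4/3}$. Choose an integer $j_0\ge0$ with $\frac1{16}h^{-4/3}<16^{j_0}\nu\le h^{-4/3}$. Append the \emph{generations} $\omega_j/\nu_j$ with weights $\nu_j:=16^{j+j_0}\nu$, for $1\le j\le n$, where $n$ is the first positive integer with $\lambda h_n\le\beta$. The total density is then equal to one on $\{\bar z\ge2h_n\}$, and it lies in $[0,1]$ elsewhere.

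In both cases we get a family $(\nu_i,A_i)$ with bounded density $\rho$ and
\begin{equation}\label{fam}
\sum_i\nu_iI(A_i)+\lambda\int_0^1(1-\rho)^2dz\le g(\lambda_0)+6\beta+o(1).
\end{equation}
Let $h_i:=1$ for the needles of the regular family, and let $h_i$ be the corresponding $h_j$ for the generations. Then $\sum_ih_i^{1/3}\le C$, the support of $A_i$ has measure at most $Ch_i$, and $h_i\ge c\sigma^{2/3}$ by \eqref{adm}.

Since $a/\delta\to0$, we can choose $d$ with $\ell/d\in\mathbb N$ and $\tilde a:=\delta\nu d^2/s=(1+o(1))a$. We place vertical needles of type $i$ on a square lattice of period $d_i:=d\sqrt{\nu/\nu_i}$. Their cross-sections are discs of area
\[
S_i(z)=\pi R_i(z)^2:=\tilde aA_i(z).
\]
The mean volume fraction is then $\phi=\sum_iS_i/d_i^2=\delta\rho/s$. The axes of a generation are put at the centers of the squares of the grid $d_i\mathbb Z^2$. The axes of the regular family are put at distinct points of the cell $(0,d)^2$, fixed relative to this cell and different from the axes of the first generation. The periods of consecutive generations have ratio $4$. Hence there is a fixed $\kappa>0$ such that the tubes of radius $\kappa d_i$ around the axes, restricted to $z\in\operatorname{supp}A_i$, are pairwise disjoint. At each height a bounded number of types is present, their periods are comparable, and each of these periods divides the largest one.

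With $r_i:=\sqrt\delta\,d_i\asymp\sqrt a\,h_i^{2/3}$, we have
\begin{equation}\label{R}
R_i\le C_0r_i,\qquad|R_i'|\le Cr_i/h_i,\qquad|R_i''|\le Cr_i/h_i^2 .
\end{equation}
By \eqref{adm}, uniformly in $i$,
\begin{equation}\label{small}
\frac\sigma{r_i}\le C\sigma^{2/9}L^{1/3}\to0,\qquad\frac{r_i}{h_i}\le C\sigma^{1/9}\to0,\qquad\frac{\sigma^2L}{h_i^2}\to0 .
\end{equation}
The energy of one needle of type $i$ will be of order $\epsilon_i:=\sigma r_ih_i\asymp Lr_i^4/h_i$, and $\sum_i\epsilon_i/d_i^2\le C\delta\delta_*$. Errors of size $o(\epsilon_i)$ per needle thus add up to $o(\ell^2\delta\delta_*)$, and we call them \emph{negligible}. By \eqref{a} and $s\tilde a/d_i^2=\delta\nu_i$,
\begin{equation}\label{lead}
\sum_i\frac1{d_i^2}\int_0^1\Big(2\pi\sigma R_i+\frac{s^2\gamma L}{4\pi}|S_i'|^2\Big)dz=(1+o(1))\,\delta\delta_*\sum_i\nu_iI(A_i).
\end{equation}

\emph{Step 2: the near field.} Consider one needle, drop the index from $R$ and $S$, and let $r$ be the distance to its axis. Let $\chi_i$ be its characteristic function and $F(r,z):=\partial_z\int_{B_r}\chi_i\,dx'$. We only use the fact that $\chi_i$ is radial and that
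\begin{equation}\label{F}
F=0\ \text{ for }r<R/2,\qquad F=S'\ \text{ for }r>2R,\qquad|F|\le CR|R'| .
\end{equation}
Let $\zeta$ be a smooth cutoff, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and set
\[
U_i:=\zeta\Big(\frac r{\kappa d_i}\Big)\frac{F}{2\pi r}\,e_r .
\]
Then $\dv'U_i=\partial_z\chi_i-S'b_i$, where $b_i$ has integral one, is supported in $\{\kappa d_i/2\le r\le\kappa d_i\}$, and satisfies $|b_i|\le Cd_i^{-2}$. We have $\ln(d_i/r_i)=L/2$, and $R^2\ln(8C_0r_i/R)\le Cr_i^2$. Hence
\begin{equation}\label{near}
\int|U_i|^2dx=\frac L{4\pi}\int_0^1|S'|^2dz+O(r_i^4/h_i),\qquad\int_{\{r<4C_0r_i\}}|U_i|^2dx=O(r_i^4/h_i),
\end{equation}
and these errors are negligible. Let $\chi$, $U$ and $q$ be the sums of $\chi_i$, $U_i$ and $S_i'b_i$ over all needles. Then $\dv'U=\partial_z\chi-q$, and the horizontal average of $q$ is $\phi'$.

\emph{Step 3: the remaining charge.} Let $D(z)$ be the largest period present at height $z$. Suppose that $f(\cdot,z)$ is $D(z)$-periodic with mean zero and that $|f|\le C\sum_i|S_i'|/d_i^2$. The Poincar\'e inequality on squares of side $D(z)$ gives
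\[
\int_{\TT_\ell}f\psi\,dx'\le CD(z)\|f\|_{L^2(\TT_\ell)}\|\nabla'\psi\|_{L^2(\TT_\ell)}\qquad\text{for all }\psi\in H^1(\TT_\ell).
\]
So there is a horizontal field $G$ with $\dv'G=f$ and
\begin{equation}\label{far}
\|G\|^2\le C\ell^2\sum_i\frac{r_i^4}{h_id_i^2}=o(\ell^2\delta\delta_*).
\end{equation}
If $f$ vanishes in the needles, then $G$ can be chosen to vanish there too. Indeed, a function $\psi$ on the perforated torus can be extended into each disc from the surrounding annulus $\{R<r<2R\}$. These annuli are disjoint, so the extension multiplies the Dirichlet integral by at most a universal factor. We then take for $G$ the gradient of the solution of the Neumann problem in the perforated torus, extended by zero.

\emph{Step 4: the induction.} Now let $s=\gamma=1$. Put $\varpi:=(1-\delta)/(1-\phi)$ and $f:=\varpi q-(1-\chi)\varpi'$. This function has horizontal mean zero and vanishes in the needles, so Step 3 applies. Define
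\[
B:=(1-\chi)\varpi e_3+\varpi U+G\quad\text{in }\Omega,\qquad B:=(1-\delta)e_3\quad\text{outside }\Omega .
\]
Since $\chi$ and $\phi$ vanish near the faces, $\dv B=0$ in $\TT_\ell\times\R$. Also $\chi B=0$, because $U$ vanishes in the needles. As $\phi\le C\delta$, we have $\varpi\to1$ uniformly and
\[
\int_\Omega(1-\chi)(B_3-1)^2dx=(1+o(1))\,\ell^2\delta^2\int_0^1(1-\rho)^2dz .
\]
The perimeter of a needle is $(1+o(1))\int2\pi R_i\,dz$, by \eqref{R} and \eqref{small}. Combining \eqref{near}, \eqref{far}, \eqref{lead} and \eqref{fam}, we get $E(\chi,B)\le\ell^2\delta\delta_*(g(\lambda_0)+6\beta+o(1))$. Since $\beta$ is arbitrary, the proof is complete.
\end{proof}

\section{Diffuse interface energy}\label{sec:diffuse}

We now turn to the ferromagnet, for which $s=2$ and
\[
m-(1-\delta)e_3=m'+(\delta-2\chi)e_3 .
\]
Let $e:=w^2|\nabla m|^2+Q|m'|^2$ denote the local energy density. The anisotropy term is needed twice in the lower bound: it contributes to the wall energy, and it limits the screening in \eqref{screen}. The next lemma shows that both uses are possible at once after smoothing. A subscript $\eps$ denotes convolution in $x'$ with a standard mollifier at the scale $\eps:=\sigma^{2/3}$, which lies between the wall width and the needle radius.

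\begin{lemma}\label{l:diff}
As $\sigma\to0$, uniformly in $m$ and $\ell$,
\begin{align}
\sigma\int_\Omega|\nabla'\chi_\eps|\,dx+Q\|m'_\eps\|^2&\le(1+o(1))\int_\Omega e\,dx,\label{d1}\\
\int_\Omega\chi_\eps(1-\chi_\eps)\,dx&\le C\sigma^{-1/3}\int_\Omega e\,dx .\label{d2}
\end{align}
\end{lemma}

\begin{proof}
We have $|m'|^2=4\chi(1-\chi)$ and $2|\nabla\chi|\le|m'||\nabla m|$. For every constant vector $V\in\R^2$, the Modica--Mortola argument \cite{modica} gives
\begin{equation}\label{mm}
w^2|\nabla m|^2+Q|m'-V|^2\ge\sigma|\nabla\chi|\,\frac{|m'-V|}{|m'|}\qquad\text{where }m'\neq0 .
\end{equation}
In particular, $\sigma|\nabla\chi|\le e$ a.e.

Fix $\eta\in(0,\frac14)$, and let $\tilde\chi$ be the truncation of $(\chi-\eta)/(1-2\eta)$ to $[0,1]$. Then $|\chi-\tilde\chi|\le|m'|^2$, and $|m'|\ge\sqrt\eta$ a.e.\ where $\nabla\tilde\chi\ne0$. Fix a point $x$ and put $V:=m'_\eps(x)$. Then
\[
e_\eps(x)=Q|V|^2+\big(w^2|\nabla m|^2+Q|m'-V|^2\big)_\eps(x).
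\]
If $|V|\le\eta^{3/2}$, then by \eqref{mm} the last term is at least $(1-\eta)(1-2\eta)\sigma|\nabla'\tilde\chi_\eps(x)|$. If $|V|>\eta^{3/2}$, then $\sigma|\nabla'\tilde\chi_\eps|\le C\sigma/\eps\le\eta Q|V|^2$ for small $\sigma$. In both cases,
\[
(1-3\eta)\big(\sigma|\nabla'\tilde\chi_\eps|+Q|m'_\eps|^2\big)\le e_\eps .
\]
Furthermore, $\sigma\int|\nabla'(\chi-\tilde\chi)_\eps|\le C(\sigma/\eps)\int|m'|^2$. Since $\eta$ is arbitrary, \eqref{d1} follows.

Finally, $\chi_\eps(1-\chi_\eps)=(\chi(1-\chi))_\eps+(\chi^2)_\eps-\chi_\eps^2$. The integral of the right-hand side is at most $\frac14\int|m'|^2+C\eps\int|\nabla'\chi|$, which gives \eqref{d2}.
\end{proof}

\begin{proposition}\label{p:lb2}
Let $p\in\mathcal K$ and $\theta\in(0,1)$. Let $\mathcal F$ stand for $\E(m)$ or for $E^\flat(\chi)$. Along any admissible sequence,
\begin{equation}\label{lb2}
\frac{\mathcal F}{\ell^2\delta\delta_*}\ge(\theta+o(1))\int_0^1p\rho\,dz+\lambda\int_0^1(1-\rho)^2dz-o(1)\int_0^1(\rho+\rho^2)\,dz .
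\end{equation}
\end{proposition}

\begin{proof}
For $E^\flat$ this follows from \eqref{flat} and \eqref{lb}, since $\chi(1-\chi)=0$. For $\E$, use \eqref{split} to write
\[
\E(m)=\ell^2\delta^2\int_0^1(1-\rho)^2dz+X,\qquad X:=\int_\Omega e\,dx+\|\Pi[m'-2(\chi-\phi)e_3]\|^2 .
\]
Horizontal convolution commutes with $\Pi$, does not increase the norm, and leaves $\phi$ unchanged. By \eqref{d1} and \eqref{screen},
\[
\sigma\int_\Omega|\nabla'\chi_\eps|+N(\chi_\eps)\le(1+o(1))X .
\]
By \eqref{d2} and $\delta_*\sigma^{-1/3}\to0$, we also have $\delta_*\int\chi_\eps(1-\chi_\eps)\le o(1)X$. It remains to apply \eqref{lb} to $\chi_\eps$.
\end{proof}

\begin{proposition}\label{p:ub2}
Under the assumptions of Theorem \ref{t:main}, $\min\E\le\ell^2\delta\delta_*(g(\lambda_0)+o(1))$.
\end{proposition}

\begin{proof}
We use the needles of Step 1 in the proof of Proposition \ref{p:ub}. We give each of them a Bloch wall and tilt the magnetization around it.

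\emph{Step 1: the walls.} By truncating the optimal wall profile, we find a smooth $\Theta:\R\to[0,\pi]$ and a length $t_0$, equal to a fixed multiple of $\sigma$, with the following properties: $\Theta=0$ on $[1,\infty)$, $\Theta(-u)=\pi-\Theta(u)$, and
\[
\frac{w^2}{t_0}\int_\R|\Theta'|^2du+Qt_0\int_\R\sin^2\Theta\,du\le(1+\beta)\sigma .
\]
For a needle of radius $R(z)>0$, define the wall width $t(z)$ by $1/t=1/t_0+4/R$. Then $t\le R/4$ and $|t'|\le|R'|/4$. In its tube, with $e_\varphi$ the azimuthal unit vector, set
\[
m^0:=\sin\Theta(u)\,e_\varphi+\cos\Theta(u)\,e_3,\qquad u:=\frac{r^2-R^2}{2Rt}.
\]
Set $m^0:=e_3$ where $R=0$ and outside the tubes.

On a slice we have $dx'=2\pi Rt\,du$, and the wall lies in $\{|r^2-R^2|\le R^2/2\}$. In the wall, $|\partial_zu|\le C|R'|/t$. By the symmetry of $\Theta$, the function $\chi_i=(1-m^0_3)/2$ has integral exactly $\pi R^2$ on each slice. It therefore satisfies \eqref{F}, and Steps 2 and 3 of the previous construction apply to it. Using the symmetry of $\Theta$ again, we find that the local energy of the slice is at most
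\begin{multline*}
2\pi R\Big(\frac{w^2}t\int|\Theta'|^2+Qt\int\sin^2\Theta\Big)+Cw^2\Big(1+|R'|^2\frac Rt\Big)\\
\le(1+\beta)2\pi\sigma R+C\sigma^2+C\sigma R|R'|^2 .
\end{multline*}
The last two terms are negligible by \eqref{R} and \eqref{small}. The map $m^0$ is locally Lipschitz outside a closed subset of the axes, so it belongs to $H^1(\Omega;\mathbb S^2)$. Its horizontal part is divergence-free, so $\Pi[(m^0)']=0$.

\emph{Step 2: the tilt.} In each tube put
\[
v:=\frac2{1+Q}\Big(1-\zeta\Big(\frac r{4C_0r_i}\Big)\Big)U_i .
\]
This field is smooth and supported where $m^0=e_3$. By \eqref{R} and \eqref{small}, $|v|\le Cr_i/h_i\to0$. Let $m:=v+\sqrt{1-|v|^2}\,e_3$ on the support of $v$, and $m:=m^0$ elsewhere. The additional exchange energy per needle is at most
\[
C\sigma^2\,\frac{r_i^4}{h_i}\Big(\frac1{r_i^2}+\frac L{h_i^2}\Big),
\]
which is negligible. The additional anisotropy energy is $Q\|v\|^2$.

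\emph{Step 3: the stray field.} Let $\chi^0:=(1-m^0_3)/2$, and let $G$ be the field in \eqref{far} for $f:=q-\phi'$. The field $(\chi^0-\phi)e_3-U-G$ is divergence-free in $\TT_\ell\times\R$. Hence
\[
\Pi[m-(1-\delta)e_3]=(\delta-2\phi)e_3+\Pi[v-2U]-2\Pi G-\Pi\big[(1-\sqrt{1-|v|^2})e_3\big].
\]
The first two terms on the right are orthogonal, and their squared norms are $O(\ell^2\delta\delta_*)$. The squared norms of the last two are $o(\ell^2\delta\delta_*)$. For $r\ge4C_0r_i$ we have $Q|v|^2+|v-2U|^2=4\gamma|U|^2$, and the region $r<4C_0r_i$ is negligible by \eqref{near}. Altogether,
\[
\E(m)\le(1+\beta)\sum_i\frac{\ell^2}{d_i^2}\int_0^12\pi\sigma R_i\,dz+4\gamma\|U\|^2+\ell^2\delta^2\int_0^1(1-\rho)^2dz+o(\ell^2\delta\delta_*).
\]
By \eqref{near}, \eqref{lead} and \eqref{fam}, this is at most $(1+\beta)\ell^2\delta\delta_*(g(\lambda_0)+6\beta+o(1))$. We conclude by letting $\beta\to0$.
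\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The upper bounds in (i) are Propositions \ref{p:ub} and \ref{p:ub2}, and the statements about $g$ and $\rho_\lambda$ are contained in Proposition \ref{p:dual}. Consider now a minimizer. Comparison with the uniform state gives $\|1-\rho\|_2\le1$, by \eqref{split} and \eqref{flat}. So all error terms in \eqref{lb2} tend to zero.

If $\lambda_0<\infty$, we take $p=p_{\lambda_0}$ and let $\theta\to1$. By \eqref{dual}, the minimal energy divided by $\ell^2\delta\delta_*$ is at least
\[
g(\lambda_0)+\lambda_0\|\rho-\rho_{\lambda_0}\|_2^2-o(1).
\]
Together with the upper bound, this proves (i) and (ii).

If $\lambda_0=\infty$, the same argument with $p=p_\mu$ gives the lower bound $g(\mu)-o(1)$ for every finite $\mu$, and (i) follows. Part (ii) follows from $\lambda\|1-\rho\|_2^2\le g(\infty)+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:crit}]
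If $\delta=c\delta_c$ with $c>0$ fixed, then $|\ln\delta|=(\frac23+o(1))|\ln\sigma|$ as $\sigma\to0$. Hence $\lambda\to c\,\frac{\tau^2}3(3/2)^{1/3}=c\lambda_c$.

To prove (i), first let $\delta=(1-\beta)\delta_c$. We apply \eqref{lb2} with $p=f^*=2\lambda_c$ and $\theta=1-\beta/2$, and obtain
\[
\frac{\mathcal F-\delta^2\ell^2}{\ell^2\delta\delta_*}\ge(\beta\lambda_c-o(1))\int_0^1\rho\,dz+(\lambda-o(1))\int_0^1\rho^2dz .
\]
The sequence of side lengths is arbitrary. So for all small $\sigma$ and all $\ell\ge1$, we have $\mathcal F>\delta^2\ell^2$ unless $\chi=0$. For both $\E$ and $E^\flat$, the difference $\mathcal F-\delta^2\ell^2$ is the sum of $-2s\delta\int_\Omega\chi$ and a term independent of $\delta$. The strict inequality therefore persists for all smaller $\delta$. If $\chi=0$, then $m=e_3$ for the ferromagnet. For the superconductor, $E(0,\cdot)$ is strictly convex and the uniform state attains the bound \eqref{flat}, so it is the unique minimizer.

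If (ii) failed, there would be a sequence $\sigma\to0$, $\delta\to0$ with $\delta\ge(1+\beta)\delta_c$ along which the uniform state is a minimizer. Since $\lambda$ is increasing in $\delta$, a subsequence satisfies $\lambda\to\lambda_0\in(\lambda_c,\infty]$. The energy of the uniform state is $\ell^2\delta\delta_*\lambda$. Theorem \ref{t:main}(i) then gives $g(\lambda_0)=\lambda_0$, whereas $g(\lambda_0)<\lambda_0$ for all $\lambda_0\in(\lambda_c,\infty]$.
\end{proof}

\end{document}
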